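# Quillen's theorem for geometric algebraic cobordism over an arbitrary base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Quillen's theorem and the Levine–Morel degree formula for the geometric cobordism ring of every finite-dimensional Noetherian scheme with an ample line bundle. The scheme may be singular, non-reduced or of mixed characteristic. In particular, the cobordism ring of Spec ℤ is the Lazard ring. We also prove that the Levine–Morel ring and the double point cobordism ring of every field, perfect or not, are the Lazard ring. The proofs use no resolution of singularities, alterations, weak factorization or motivic homotopy theory.

## 1. Introduction

Let $\mathbb L$ be the Lazard ring, graded by dimension. Levine and Morel's ring $\Omega_*(k)$ [LM] and Levine and Pandharipande's double point ring $\omega_*(k)$ [LP] are built from smooth projective varieties over a field $k$. Their definitions, recalled in [GK], make sense in any characteristic.

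Annala extended the double point theory to a general base $S$. His ring $\underline\Omega^*(S)$ is generated by projective quasi-smooth (derived lci) morphisms $V\to S$, modulo double point relations, and is graded by virtual codimension. His algebraic cobordism $\Omega^*(S)$ is a quotient of it [A1, §2.3].

**Previous results.**

- In characteristic zero, $\Omega_*(k)=\omega_*(k)=\mathbb L$. For a smooth variety $X$, the $\mathbb L$-module $\Omega^*(X)$ is generated by $1$ and by classes of positive codimension [LM, LP]. This is the analogue of Quillen's theorem [Q]. González and Karu [GK] removed the quasiprojectivity assumption. These proofs rest on resolution and weak factorization.
- Annala conjectured that $\Omega^*(\operatorname{Spec}R)=\mathbb L$ for Noetherian local $R$. For fields he proved this in dimensions at most 2, after inverting the characteristic [A1].
- Bachmann and Hopkins [BH] computed the homotopy-theoretic ring $\mathrm{MGL}_{2*,*}(k)$ integrally. Chen and Ding [CD] extend this to regular local rings, assuming the resolution theorems announced in December 2026.
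- The report [JS] states that $\Omega^*(X)\cong \mathrm{MGL}^{2*,*}(X)$ for smooth quasiprojective $X$ over a perfect field. It also sketches a proof of Annala's conjecture for local rings.

**Theorem A.** *Let $S$ be a connected Noetherian scheme, or derived scheme, of finite dimension with an ample line bundle. Let $d$ be the dimension of the closure $S_0$ of its set of closed points. Then:*

1. *$\underline\Omega^i(S)=0$ for $i>d$.*
2. *$\underline\Omega^*(S)=\mathbb L\cdot 1\ \oplus\ \sum_{i=1}^d\mathbb L\cdot\underline\Omega^i(S)$, and the first summand is free.*
3. *If $d\le1$, then $\underline\Omega^1(S)$ is generated by first Chern classes of line bundles.*

*The same holds for $\Omega^*(S)$. In particular, both rings equal $\mathbb L$ for $S=\operatorname{Spec}\mathbb Z$ and for every connected semilocal $S$.*

Part 2 is a degree formula. For every projective quasi-smooth $V\to S$ and every $s\in S$,
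$$[V\to S]=[V_s]\cdot 1+\sum_j a_j\,[Z_j\to S],\qquad [V_s],\,a_j\in\mathbb L,$$
where each $Z_j$ has positive virtual codimension.

**Theorem B.** *For every field $k$, both $\Omega_*(k)$ and $\omega_*(k)$ are isomorphic to $\mathbb L$. Two smooth projective $k$-varieties are double point cobordant if and only if they have the same Chern numbers.*

**What is new.** In view of [JS], I claim no priority for the local case of Theorem A, for smooth $S$ over a perfect field, or for $\Omega_*(k)$ with $k$ perfect. To my knowledge, Theorem A is new for global singular schemes and for arithmetic schemes, including $\operatorname{Spec}\mathbb Z$. Theorem B is new for imperfect fields, where resolution produces regular varieties rather than smooth ones. Nothing below depends on the recent announcements.

**Method.** Work modulo $\mathbb L_{>0}$. We show that the group of classes of relative dimension $n>0$ has bounded exponent and is divisible by every prime $\ell$. Hence it is zero.

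The bound comes from Riemann–Roch without denominators and from linkage. Linkage is used in a related way in [KoV] and [CD, Theorem 3.1].

Divisibility follows the idea of Quillen's power operations [Q] and Vishik's symmetric operations [V]. Their quotient $V^\ell/(\mathbb Z/\ell)$ is wild when $\ell$ is not invertible. We replace it by a tame stack, defined over $\mathbb Z$, of nonconstant maps to $V$ from degree $\ell$ divisors on the affine line. Related weighted blow-ups appear in [PRY].

## 2. The additive theory

### 2.1 Two settings

We treat two settings in parallel. Throughout, $\mathbb P(E)$ parametrizes lines and $\xi=c_1(\mathcal O(1))$. A bundle is *filtered* if it has a filtration with line bundle quotients.

**(sm)** Here $S=\operatorname{Spec}k$ with $k$ infinite. A *variety* is a smooth projective $k$-scheme of pure dimension, and a *divisor* is a smooth divisor.

Let $A_n(X)$ be the group generated by morphisms $Y\to X$ from varieties of dimension $n$. Disjoint union is addition, and we impose
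$$\sum m_i[D_i\to X]=0 \tag{1}$$
whenever the $D_i$ are divisors in a variety $W\to X$ with $\bigotimes\mathcal O(D_i)^{m_i}$ trivial.

Given a line bundle $L$, write $L|_Y=\mathcal O(H-H')$ using Bertini, and set $c_1(L)[Y]=[H]-[H']$. This respects (1), because $H,H'\subset W$ can be chosen transverse to all the $D_i$.

**(der)** Here $S$ is as in Theorem A, possibly disconnected. A *variety* is a projective quasi-smooth derived $S$-scheme of pure virtual relative dimension, which we call its *dimension*. A *divisor* is the derived zero locus of a section of a line bundle. Fibre products and blow-ups are derived [KR].

We use the following facts, all recalled in [A1, §2]. The rings $\underline\Omega^*$ have pull-backs and projective quasi-smooth push-forwards, satisfying base change and the projection formula. The class $c_1(L)$ is the class of the zero locus of any section of $L$. First Chern classes obey a formal group law [A2, Theorem 3.15]. The resulting map $\mathbb L\to\Omega^*(S)$ is injective.

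Put $A_*(X)=\underline\Omega^*(X)/\mathbb L_{>0}\underline\Omega^*(X)$, graded by dimension over $S$.

In both settings we have push-forwards, smooth projective pull-backs, and commuting operators $c_1(L)$. These are additive in $L$ and satisfy $c_1(\mathcal O(D))[Y]=[D]$. Let $Z\subset Y$ be varieties with normal bundle $\mathcal N$. The fibres of $\mathrm{Bl}_{Z\times0}(Y\times\mathbb P^1)\to\mathbb P^1$ give
$$[Y]=[\mathrm{Bl}_ZY]+[\mathbb P(\mathcal N\oplus\mathcal O)]\quad\text{in }A_*(Y).\tag{2}$$

### 2.2 Excess dimension

This subsection concerns (der). We use prime avoidance in the following form. Given an ample $H$, a line bundle $L$ and finitely many points, $L\otimes H^j$ has a section vanishing at none of them for all sufficiently divisible $j$.

For a closed subset $V$ of a projective $S$-scheme, put
$$\dim_0V=\sup_{s\in S_0}\big(\dim\overline{\{s\}}+\dim V_s\big).$$
This is nonnegative unless $V$ is empty. By the dimension inequality, it drops when we cut with a hypersurface that avoids the generic points of $V|_{S_0}$.

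The *excess* of a variety of dimension $n$ is $\dim_0V-n$. Let $F_e\subset\underline\Omega^*(S)$ be the $\mathbb L$-span of the varieties of excess at most $e$. It vanishes in degrees greater than $e$.

Let $\Gamma(V)\subset\underline\Omega^*(V)$ be the $\mathbb L$-span of the classes $g_*(c_1(L_1)\cdots c_1(L_j))$, where $g:V'\to V$ is smooth and projective. It is a subring. These subrings are stable under pull-back and under smooth projective push-forward.

**Lemma 2.1.** *If $V$ has excess at most $e$, then $\Gamma(V)$ pushes forward into $F_e$. In particular, $\Gamma(V)$ vanishes in degrees above the Krull dimension of $V$.*

*Proof.* Smooth projective morphisms do not increase excess. So it suffices to treat products of first Chern classes on $V$, which we do by induction on $\dim_0V$.

Write $L_1=\mathcal O(H-H')$, where $H$ and $H'$ have smaller $\dim_0$, hence excess at most $e$. The formal group law gives $c_1(L_1)=a[H]+a'[H']$, where $a,a'$ are $\mathbb L$-polynomials in first Chern classes. Now apply the induction hypothesis to $H$ and $H'$. For the last assertion, take $S=V$. ∎

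### 2.3 Projective bundles

**Proposition 2.2.** *Let $E$ be a bundle of rank $r$ on a variety $Y$, with projection $\pi:\mathbb P(E)\to Y$.*

(a) *The class $\sigma_a=\pi_*(\xi^a[\mathbb P(E)])$ is $0$ for $a<r-1$ and is $[Y]$ for $a=r-1$. In (der), this holds in $\Gamma(Y)/\mathbb L_{>0}\Gamma(Y)$.*

(b) *There is a variety $Y'\to Y$ on which $E$ is filtered, with $[Y']=[Y]$ in $A_*(Y)$.*

*Proof. Filtered bundles.* Every scheme in this step is smooth and projective over $Y$. So in (der) the computation takes place in $\Gamma(Y)/\mathbb L_{>0}\Gamma(Y)$.

Apply (2) to the section of $\mathbb P(L\oplus\mathcal O)$ with normal bundle $L$. This gives $[\mathbb P(L\oplus\mathcal O)]=0$. An extension of $L_2$ by $L_1$ degenerates to the split one inside an extension of $L_2$ by $L_1\boxtimes\mathcal O(1)$ on $Y\times\mathbb P^1$. So $\sigma_0=0$ when $r=2$.

For $r>2$, let $Q$ be the rank two quotient of $E$ given by the filtration. Let $G\subset\mathbb P(E)\times_Y\mathbb P(Q)$ be the divisor where $\mathcal O_E(-1)\to Q/\mathcal O_Q(-1)$ vanishes. It is the projectivization of a filtered bundle of rank $r-1$ on $\mathbb P(Q)$, so its class is zero by induction.

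On the other hand, $G$ lies in a filtered $\mathbb P^1$-bundle over $\mathbb P(E)$. There it is linearly equivalent to a section, up to a line bundle pulled back from $\mathbb P(E)$. By the rank two case, $[G]$ pushes forward to $[\mathbb P(E)]$. So $\sigma_0=0$ for all $r\geq2$.

If $E'\subset E$ is the corank one step of the filtration, then
$$\xi[\mathbb P(E)]=[\mathbb P(E')]-c_1(E/E')[\mathbb P(E)].$$
Induction on $a$ now proves (a).

*General bundles in (sm).* Induct on $\dim Y$. A sufficiently ample twist of $E$ generates its 1-jets, so it has a section with smooth zero locus $Z$ of codimension $r$. On $\mathrm{Bl}_ZY$ the bundle $E$ has a line subbundle. By (2) and induction, $[\mathrm{Bl}_ZY]=[Y]$. Repeating with the quotient bundle gives (b). Then (a) follows from the filtered case on $Y'$.

*General bundles in (der).* We first show that $\pi^*$ is injective on $\underline\Omega^*(Y)$. For $y\in Y$, blow up the zero locus of a section of a twist of $E$ that is nonzero at $y$. This blow-up maps to $\mathbb P(E)$. By the double point relation, its class is $1-\epsilon_y$, where $\epsilon_y$ is represented by schemes with empty fibre over $y$. A suitable finite product of the $\epsilon_y$ is zero. If $\pi^*\alpha=0$, then $\alpha=\epsilon_y\alpha$ for every $y$, so $\alpha=0$.

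Now induct on $r$. Let $q:\mathrm{Fl}\to Y$ be the flag bundle, viewed as a tower of projective bundles. Let $\mu$ be the product of the top powers of the classes $\xi$ of its stages, and put $\kappa=q_*\mu$. By induction, $\kappa\equiv\sigma_{r-1}$ modulo $\mathbb L_{>0}\Gamma(Y)$.

By the filtered case, $q^*\kappa-1\in\mathbb L_{>0}\Gamma(\mathrm{Fl})$. This element has degree zero, so it is nilpotent by Lemma 2.1. Since $q^*$ is injective, $\kappa$ is a unit of $\Gamma(Y)$.

Let $\epsilon$ be the difference between the two sides of (a). Then $\kappa\epsilon=q_*(\mu\, q^*\epsilon)\in\mathbb L_{>0}\Gamma(Y)$, which proves (a). A zero locus representing $\mu$ gives (b). ∎

In particular $[\mathbb P^m\times Y]=0$ for $m>0$, and blow-ups preserve fundamental classes. A hypersurface of relative degree $j$ in a $\mathbb P^1$-bundle over $Y$ has class $j[Y]$.

Let $V\subset P$ have codimension $r\ge1$, and let $\rho:\tilde P\to P$ be the blow-up, with exceptional divisor $E$. For first Chern classes $\zeta_i$ on $P$, Proposition 2.2 gives the *linkage formula*
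$$\rho_*\Big(\prod_{i=1}^r\big(\zeta_i-c_1\mathcal O(E)\big)[\tilde P]\Big)=\zeta_1\cdots\zeta_r[P]-[V].\tag{3}$$

Define Chern classes on $A_*$ by inverting the Segre series, as in [F, §3.2]. If $E$ is filtered with roots $x_i$, then $\prod(\xi+x_i)[\mathbb P(E)]=0$, so $c(E)=\prod(1+x_i)$. By (b), the splitting principle and the Whitney formula hold. Chern classes therefore extend to $K_0$.

**Lemma 2.3.** *For $V\subset P$ as above, $c_r(\mathcal O_V)[P]=(-1)^{r-1}(r-1)!\,[V]$.*

*Proof.* We follow [F, §15.3]. On $\mathrm{Bl}_{V\times0}(P\times\mathbb P^1)$, apply $c_r(\mathcal O_{V\times\mathbb P^1})$ to the relation $[P]=[\tilde P]+[\mathbb P(\mathcal N\oplus\mathcal O)]$. The complex is acyclic on $\tilde P$. On $\mathbb P(\mathcal N\oplus\mathcal O)$ it is the Koszul complex of a section of $\mathcal N(1)$. By the splitting principle, its $r$-th Chern class there is $(-1)^{r-1}(r-1)!\,c_r(\mathcal N(1))$. Finally, $c_r(\mathcal N(1))$ pushes forward to $[V]$ by Proposition 2.2. ∎

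## 3. Intersection numbers on orbifolds

Fix $N\geq1$ and $n\geq0$. Call an $S$-stack *$N$-projective* if it has a representable projective morphism to a weighted projective stack $\mathcal P(N,\dots,N)_S$. This property passes to closed substacks, projective bundles and base changes.

Call a line bundle $\Lambda$ *faithful* if every geometric stabilizer acts on it faithfully through $\mu_N$. We use the standard theory of tame stacks [AOV]. A classical $N$-projective stack has a projective coarse space, to which the $N$-th power of any line bundle descends. Conversely, a stack with finite diagonal, projective coarse space and a faithful $\Lambda$ is $N$-projective: twist $\Lambda$ by a high power of an ample bundle.

An *orbifold* is a smooth (respectively quasi-smooth) $N$-projective stack of pure dimension, together with a faithful line bundle $\Lambda$. Substacks and pull-backs carry the induced $\Lambda$.

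**Lemma 3.1.** *For orbifolds $\mathcal Y$ of dimension $n+r$, there are symmetric multilinear expressions $\int_{\mathcal Y}L_1\cdots L_r\in A_n(S)[1/N]$ with the following properties.*

(i) *If $\mathcal Y$ is a scheme, the expression is $c_1(L_1)\cdots c_1(L_r)[\mathcal Y]$.*

(ii) *For a divisor $\mathcal D$, we have $\int_{\mathcal Y}\mathcal O(\mathcal D)L_2\cdots L_r=\int_{\mathcal D}L_2\cdots L_r$.*

(iii) *If $\mathcal Y\to Y$ is smooth (respectively quasi-smooth), then $[Y'\to Y]\mapsto\int_{\mathcal Y\times_YY'}L_1\cdots L_r$ descends to the relevant graded piece of $A_*(Y)$.*

*Proof. (der).* Pull back the cover $\mathbb P^m\to\mathcal P(N,\dots,N)$ that extracts $N$-th roots of the coordinates. This gives a variety $\hat{\mathcal Y}\to\mathcal Y$. Set $\int_{\mathcal Y}=N^{-m-1}\int_{\hat{\mathcal Y}}$.

The cover is a tower of $m+1$ hypersurfaces of degree $N$ in $\mathbb P^1$-bundles. Comparing two such covers with their fibre product shows that the choice does not matter. The three properties follow from the case of schemes.

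*(sm).* We use the device of [KV]. Suppose first that the locus $\Sigma$ of nontrivial stabilizers has codimension at least $n+2$. Take very ample bundles on the coarse space.

Call a tuple of sections *good* if the whole tuple, and each subtuple of length $r-1$, cuts out a transverse intersection missing $\Sigma$. Goodness is an open condition, and it is nonempty by Bertini.

Any two good tuples are joined, through a general third one, by a chain of good tuples in which one section changes at a time. By (1), the class of the complete intersection is therefore independent of the tuple. It is also additive in each bundle. Extend it multilinearly, inverting $N$.

For (ii), suppose that $\mathcal D$ also satisfies the codimension condition. We may take $L_2,\dots,L_r$ very ample. Apply (1) on a general complete intersection of dimension $n+1$, which is a scheme.

For general $\mathcal Y$, let $\mathcal Y'=\mathbb P(\mathcal O^{\oplus(n+2)}\oplus\Lambda^{\oplus(n+2)})$. Its points with nontrivial stabilizer lie in the two evident subbundles, which have codimension $n+2$. Define
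$$\int_{\mathcal Y}L_1\cdots L_r=\int_{\mathcal Y'}L_1\cdots L_r\,\xi^{2n+3}.$$
Property (ii) is inherited. Property (i) follows from Proposition 2.2, and (iii) follows from (ii). ∎

A *cone* of rank $m$ over a variety $Y$ is an affine $Y$-scheme $J$ with a $\mathbb G_m$-action that is locally $Y\times\mathbb A^m$, with positive weights dividing $N$. Then $\mathcal P(J)=[(J\setminus0)/\mathbb G_m]$ is an orbifold, with $\Lambda=\mathcal O(1)$.

Call $J$ *filtered* if there are cones $J=J_m\supset\dots\supset J_0=Y$ such that $J_{i-1}$ is cut out in $J_i$ by a section, of weight $w_i$, of a line bundle $M_i$ from $Y$.

**Lemma 3.2.** *Let $Y$ have dimension $n$, and let $J$ be a filtered cone of rank $m$ over $Y$. Let $\beta$ be a product of $b\le m-1$ line bundle classes from $Y$. Then $w_1\cdots w_m\int_{\mathcal P(J)}\Lambda^{m-1-b}\beta$ is $[Y]$ if $b=0$, and is $0$ otherwise.*

*Proof.* If $b$ exceeds the Krull dimension of $Y$, then $\beta[Y]=0$, and the claim follows from (ii) and (iii). We use descending induction on $b$, for all $m$ at once.

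Put $a=m-1-b$ and $K_i=J_i\times\mathbb A^{m-i}$, where the new coordinates have weight one. In $\mathcal P(K_i\times\mathbb A^1)$, the divisors $\mathcal P(K_i)$ and $\mathcal P(K_{i-1})$ have classes $\Lambda$ and $w_i\Lambda+M_i$. Therefore
$$\int_{\mathcal P(K_{i-1})}\Lambda^a\beta-w_i\int_{\mathcal P(K_i)}\Lambda^a\beta=\int_{\mathcal P(K_i\times\mathbb A^1)}\Lambda^a\beta M_i,$$
and the right side vanishes by induction. It remains to compute on $\mathcal P(K_0)=Y\times\mathbb P^{m-1}$. There we obtain $\beta[Y\times\mathbb P^b]$, which is $[Y]$ for $b=0$ and zero otherwise. ∎

## 4. Division by a prime

Fix a prime $\ell$, and put $N=(\ell-1)!$.

Let $\mathrm{Pol}\cong\mathbb A^\ell_{\mathbb Z}$ be the scheme of monic polynomials $g(z)$ of degree $\ell$. Let $D\subset\mathbb A^1\times\mathrm{Pol}$ be the universal zero scheme. The group $\mathrm{Aff}=\{z\mapsto\alpha z+\beta\}$ acts on $\mathbb P^1$, $\mathrm{Pol}$ and $D$.

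Define an invariant closed subscheme $B\subset\mathrm{Pol}\times\mathbb P^1$ of pairs $(g,c)$ as follows:

- over $\mathbb Z[1/\ell]$, we require $c\ne\infty$ and $g=(z-c)^\ell-s$ for some $s$;
- over $\mathbb Z[1/N]$, writing $c=c_1/c_0$, we require $g'$ to be a scalar multiple of $(c_0z-c_1)^{\ell-1}$.

The two definitions agree on the overlap. The part $c\ne\infty$ is $\mathbb A^2_{\mathbb Z}$, with coordinates $c,s$. Near $c=\infty$, put $\lambda=1/c$, $g'=b(\lambda z-1)^{\ell-1}$ and $a=g(0)$. Then $B$ is
$$\operatorname{Spec}\mathbb Z[1/N][\lambda,a,b]/(b\lambda^{\ell-1}-\ell).$$
So $B$ is flat and lci of relative dimension 2, and its divisor $\{c=\infty\}$ is $\mathbb A^2_{\mathbb F_\ell}$.

At a geometric point of $B$, the roots of $g$ have one of two forms. They are $c+\zeta^i\rho$ with $\zeta^\ell=1$, or, in characteristic $\ell$, they are $z_0+i\rho$ with $i\in\mathbb F_\ell$. Since $\ell$ is prime, we obtain:

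**(E)** *For any valuation, the differences $z_i-z_j$ ($i\ne j$) of the roots all have the same value, possibly infinite.*

Let $V$ be a variety of dimension $n$. The Weil restriction $\mathrm{Map}(D,V)$ is smooth (respectively quasi-smooth) of relative dimension $\ell n$ over $\mathrm{Pol}_S$. Let $U(V)$ be its open subset of nonconstant maps, and set
$$\mathcal Q(V)=[\,(U(V)\times_{\mathrm{Pol}}B)/\mathrm{Aff}\,].$$

We make one modification. In (sm) with $\operatorname{char}k=\ell$, replace $B_k$ by its smooth invariant closed subscheme $\{g'=0\}\cong\mathbb A^1\times\mathbb P^1$. This does not change the part $c\ne\infty$.

In all cases $\mathcal Q(V)$ is smooth (respectively quasi-smooth) of dimension $\ell n$. Let $\Lambda$ be the line bundle given by the character $\alpha^{\pm1}$. Choose the sign so that the coefficient of $z^j$ in a map has weight $j$.

**Lemma 4.1.** *$\mathcal Q(V)$ is an orbifold.*

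*Proof.* Let $\bar B\subset\mathrm{Pol}$ be the scheme-theoretic image of $B$. Embed $V$ in $X_S$, where $X=\mathbb P^M_{\mathbb Z}$. Then $\mathcal Q(V)$ is closed in a $\mathbb P^1$-bundle over the base change of $\bar{\mathcal Q}=[U(X)_{\bar B}/\mathrm{Aff}]$. It suffices to show that $\bar{\mathcal Q}$ is $N$-projective and that $\Lambda$ is faithful.

*Stabilizers.* At a geometric point $(g,f)$, some affine coordinate of $f$ is represented by a polynomial $\phi$ of degree $e$, with $1\le e<\ell$. The stabilizer group scheme preserves both $g$ and $\phi$. One of $\ell$ and $e$ is invertible in the field. So the stabilizer fixes a point of $\mathbb A^1$, namely the barycentre of the roots of $g$ or of $\phi$. Hence $\alpha$ embeds it in $\mathbb G_m$. The leading coefficient of $\phi$ gives $\alpha^e=1$. Thus $\Lambda$ is faithful.

*A projective cover.* Order the roots $z_1,\dots,z_\ell$ of $g$ and translate so that $z_1=0$. This gives a finite flat cover $\bar{\mathcal Q}^{\rm ord}\to\bar{\mathcal Q}$, where $\bar{\mathcal Q}^{\rm ord}$ is a quotient by $\mathbb G_m$. Evaluation at the roots maps it to $X^\ell$.

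The open sets $O^\ell$, with $O\subset X$ affine, cover $X^\ell$. Over $O^\ell$, the space of all maps is $\operatorname{Spec}C$ for a graded ring $C$. This ring is generated by the $z_i$, of degree $-1$, and by the coefficients $x_j$, of degree $j$, in
$$x\circ f=\sum_{j<\ell}x_jz^j,$$
where $x$ runs over generators of $\mathcal O(O)$. The constant maps form the locus $V(C_{>0})$. So over $O^\ell$ the stack $\bar{\mathcal Q}^{\rm ord}$ is proper over its coarse space $\operatorname{Proj}C_{\ge0}$.

We claim that $C_0$ is finite over $\mathcal O(O^\ell)$. It is generated by the monomials $x_jz_{i_1}\cdots z_{i_j}$. Consider a map from $C$ to a valued field under which $\mathcal O(O^\ell)$ is integral. We must show that these monomials are integral.

If all the $z_i$ vanish, this is clear. Otherwise put $t=z_2$. By (E), the $\ell$ elements $z_i/t$ are integral and have unit differences. The polynomial $\sum x_jt^jw^j$ takes integral values at them. By Lagrange interpolation, each $x_jt^j$ is integral. This proves the claim. Hence $\bar{\mathcal Q}^{\rm ord}$ is proper, with projective coarse space.

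*Descent.* Separatedness and universal closedness descend along a finite surjection. So $\bar{\mathcal Q}$ is proper. Its diagonal is affine, hence finite.

Take an ample bundle on the coarse space of the cover. For each point of $\bar{\mathcal Q}$, some power of this bundle has a section $\sigma$ that vanishes nowhere above the point. The norms of finitely many such sections, of a common degree, define a morphism from $\bar{\mathcal Q}$ to a projective space. The preimage of each fibre in the coarse space of the cover is proper and lies in an affine set $\{\sigma\neq0\}$. It is therefore finite. So the coarse space of $\bar{\mathcal Q}$ is finite over a projective space. ∎

**Proposition 4.2.** *If $n\geq1$, then $A_n(S)=\ell A_n(S)$.*

*Proof.* Let $V$ have dimension $n$, and let $\mathcal E\subset\mathcal Q(V)$ be the divisor $g(c)=0$. The rational function $g(c)$ has a pole of order $\ell$ along $c=\infty$, and it transforms by $\alpha^\ell$. Hence
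$$\mathcal O(\mathcal E)\cong L^{\otimes\ell}\tag{4}$$
for a line bundle $L$ on $\mathcal Q(V)$.

On $\mathcal E$ we have $g=(z-c)^\ell$. Translating $c$ to $0$ identifies $\mathcal E$ with $[J(V)^{\rm nonconst}/\mathbb G_m]$, where
$$J(V)=\mathrm{Map}(\operatorname{Spec}\mathbb Z[z]/z^\ell,V)$$
is the jet scheme. Put $m=(\ell-1)n$. We claim that
$$N^n\int_{\mathcal E}\Lambda^{m-1}=[V].\tag{5}$$

Embed $V$ in a smooth $P$ of dimension $n+r$, with normal bundle $\mathcal N$. In (sm), take $P=V$. By Proposition 2.2(b) and Lemma 3.1(iii), we may pull back to a variety on which $T_P$ and $\mathcal N$ are filtered.

In étale coordinates, $J(P)|_V$ is a cone with $n+r$ coordinates of each weight $1,\dots,\ell-1$. On the locus of jets that are constant modulo $z^j$, the coefficient of $z^j$ is a section of $T_P$ of weight $j$. So this cone is filtered, and the product of its weights is $N^{n+r}$.

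Next suppose that a jet of $P$ lies in $V$ modulo $z^j$. The obstruction to its lying in $V$ modulo $z^{j+1}$ is a section of $\mathcal N$ of weight $j$, and the space of lifts is the derived zero locus of that section. Thus $\mathcal E$ is cut out in $\mathcal P(J(P)|_V)$ by successive divisors of classes $j\Lambda+M_i$. Here $1\le j<\ell$, and $M_1,\dots,M_r$ are the line bundle quotients of $\mathcal N$. Lemma 3.2 gives $\int_{\mathcal E}\Lambda^{m-1}=N^r\cdot N^{-n-r}[V]$, which is (5).

By (4) and (5),
$$[V]=\ell N^n\int_{\mathcal Q(V)}\Lambda^{m-1}L\quad\text{in }A_n(S)[1/N].$$
Since $N$ is prime to $\ell$, the proposition follows. ∎

For $n=0$, the same computation with one extra coordinate of weight one gives
$$\int_{\mathcal P(J(V)\times\mathbb A^1)}1=[V],\tag{6}$$
where $\mathcal P$ again denotes the quotient of the complement of the zero section.

## 5. Proof of Theorem A

We work in (der), with $S$ connected, and write $A^i=A_{-i}$.

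### 5.1 Vanishing

Let $V\subset P=\mathbb P^M_S$ have codimension $r\geq1$ and excess at most $e$, where $e>d$. The exceptional divisor $E$ of $\tilde P$ is a $\mathbb P^{r-1}$-bundle over $V$. So $\tilde P$ has excess at most $\max(d,e-1)=e-1$.

By Proposition 2.2(a) and Lemma 2.1,
$$[V]\equiv c_1(\mathcal O(-E))^{r-1}c_1(\mathcal O(E))[\tilde P]\pmod{\mathbb L_{>0}F_e}.$$
The right side lies in $F_{e-1}$. Thus $F_e=F_{e-1}+\mathbb L_{>0}F_e$. Since $F_e$ is bounded above in degree, the graded Nakayama lemma gives $F_e=F_{e-1}$. Hence $\underline\Omega^*(S)=F_d$, which proves part 1.

### 5.2 Bounded torsion

Let $\mathrm{Ch}^*(S)\subset A^*(S)$ be the subring generated by Chern classes. It is zero in negative degrees and is $\mathbb Z\cdot 1$ in degree zero.

**Proposition 5.1.** *For $n\ge-d$, we have $(d+\max(n,0))!\,A_n(S)\subset\mathrm{Ch}^{-n}(S)$.*

*Proof.* Let $V$ have dimension $n$. Below, $T$ denotes a product of projective spaces over $S$, of relative dimension $t$. We enlarge $T$ as we go.

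For $W$ projective over $T$, let $\tau(x)=\dim\Omega_{W/T}\otimes k(x)$. Define
$$\delta(W)=\max_s\dim W_s-t,\qquad \nu(W)=\max_{s,\;j\geq0}\big(\dim\{\tau\ge j\}_s+j\big)-t,$$
where $s$ runs over the geometric points of $S$.

*Step 1: universal linkage.* Let $W\subset P=\mathbb P^M_T$ be quasi-smooth of relative dimension $n=M-r$ over $T$, with $r\ge1$. Along the exceptional divisor of $\tilde P$, the function $\tau$ exceeds its value on $W$ by at most $r$. Hence
$$\delta(\tilde P)\le\max(M,\delta(W)+r-1),\qquad\nu(\tilde P)\le\max(2M,\nu(W)+2r-1).$$

Embed $\tilde P$ in a projective space over $T$, using $\mathcal O(-E)$ twisted by a line bundle from $P$. Enlarge $T$ by the dual projective space and take the universal hyperplane section.

At a point with tangent dimension $\tau$, the hyperplanes containing the tangent space have codimension $\tau$ among the hyperplanes through the point. Every other hyperplane through the point lowers $\tau$ by one. So this operation replaces $(\delta,\nu)$ by at most $(\delta-1,\max(\nu-2,\delta-1))$.

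After $r$ such cuts we obtain $W'$, of relative dimension $n$, with
$$\delta(W')\le\max(n,\delta(W)-1),\qquad\nu(W')\le\max(2n,\,n,\,\nu(W)-1,\,\delta(W)-1).$$
By (3), $[W']\equiv-[W]$ modulo $\mathrm{Ch}^*(T)$. Start from $V$ and iterate. We reach a scheme $W\to T$ with
$$[W]\equiv\pm[V_T]\bmod\mathrm{Ch}^*(T),\qquad\delta(W)\le n,\qquad\nu(W)\le n^*:=\max(2n,n).$$

*Step 2: universal projection.* Put $K=n^*+d+1$. Embed $W$ in a projective space over $T$, and enlarge $T$ so that it carries $K+1$ universal linear forms. Let $\mathrm{Bad}\subset T$ be the closed set over which these forms fail to embed the fibre of $W$ in $\mathbb P^K$.

Vanishing at a given point imposes $K+1$ conditions on the forms. Failing to separate a given subscheme of length two imposes $K$ conditions.

The length two subschemes of the fibres of $W_s\to T_s$ form a family of dimension at most $t+\nu(W)$. To see this, stratify by the larger of the values of $\tau$ at the points of the subscheme, and note that $\tau$ bounds the local fibre dimension.

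So $\mathrm{Bad}$ has codimension at least $d+1$ in every $T_s$. Therefore $\dim_0\mathrm{Bad}<t$.

*Step 3: a multisection.* Fix a prime $\ell$. By prime avoidance, there is an intersection $Z\subset T$ of $t$ hypersurfaces that misses $\mathrm{Bad}$. We may prescribe the classes of these hypersurfaces modulo $\ell$. Choose them congruent to the hyperplane classes whose product is a section of $T\to S$. Then $[Z]=m\cdot1$ in $A^0(S)$, with $m\equiv1\pmod\ell$.

Now $W_Z$ embeds in a $\mathbb P^K$-bundle over $Z$, with codimension
$$r=K-n=d+\max(n,0)+1.$$
By the projective bundle theorem in $K$-theory, $[\mathcal O_{W_Z}]$ is a combination of powers of $\mathcal O(1)$. The coefficients are built from the tautological bundles on $T$ and the direct images of the $\mathcal O_W(j)$, so they come from $K_0(T)$.

By Lemma 2.3, $(r-1)![W_Z]\in A^*(Z)$ is the restriction of an element of $\mathrm{Ch}^*(T)$. Pushing forward to $S$ gives $m\,(r-1)!\,[V]\in\mathrm{Ch}^*(S)$. As $\ell$ varies, the integers $m$ generate the unit ideal. ∎

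Propositions 4.2 and 5.1 together give
$$A_n(S)=0\qquad(n>0).\tag{7}$$
This also holds for disconnected $S$, one component at a time.

### 5.3 Degree zero

The Euler characteristic of the structure sheaf of a derived fibre is locally constant and respects double point relations. By part 1 applied to a residue field, it vanishes on $\underline\Omega^{>0}(S)$. So it defines a ring homomorphism $\deg:A^0(S)\to\mathbb Z$.

Write $A^0(S)=\mathbb Z\oplus I$, with $I=\ker\deg$. Proposition 5.1 gives $d!\,I=0$. We show that $I=0$.

**Lemma 5.2.** *Every $x\in A^0(S)$ satisfies $x^\ell\equiv x\pmod\ell$.*

*Proof.* It suffices to treat $x=[V]$. Let $B^{\rm ord}$ parametrize points of $B$ together with an ordering of the roots such that $z_1=0$. Let $Y=\mathrm{Map}(D,V)_{B^{\rm ord}}$, and put $t=z_2$.

Take a projective line with a coordinate $y$ of weight one. Remove from $Y\times\mathbb P^1$ the closed sets
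$$\{y=0,\ f\text{ constant}\}\qquad\text{and}\qquad\{y=\infty,\ t=0\}.$$
Let $\mathcal M$ be the quotient of what remains by $\mathbb G_m$. It is quasi-smooth of dimension one, and its stabilizers are trivial away from $y=0$.

We check that $\mathcal M$ is an orbifold. As in Lemma 4.1, replace $V$ by $X$ and forget $c$. Map the resulting stack to $X^\ell\times\mathbb P^1$, using the invariant function $u=yt$.

- Over $u\ne\infty$, the proof of Lemma 4.1 applies to $C[y]$, because (E) makes each $yz_i$ integral over $u$.
- Over $u\ne0$, the roots are distinct, and the map is finite by (E).

So a power of $\Lambda$ is relatively ample on the coarse space, as required.

The invariant rational function $yc$ gives a linear equivalence
$$\{y=0\}+\{c=0\}\sim\{y=\infty\}+\{c=\infty\}.$$
We compute the four classes in $A^0(S)[1/N]$.

- The divisor $\{y=0\}$ is the cover of $\mathcal Q(V)$ that orders the roots. It is a tower of hypersurfaces of degrees $\ell,\ell-1,\dots,1$ in $\mathbb P^1$-bundles. Its class is $\ell!\int_{\mathcal Q(V)}1$.
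- On $\{c=0\}$ we have $g=z^\ell$. This divisor is the cover of $\mathcal P(J(V)\times\mathbb A^1)$ that orders the remaining $\ell-1$ roots. By (6), its class is $Nx$.
- The divisor $\{y=\infty\}$ is $V^\ell\times B^{\rm ord}_{t=1}$. Its class is $\beta x^\ell$, with $\beta$ independent of $V$.
- The divisor $\{c=\infty\}$ is quasi-smooth of relative dimension one over the derived scheme $S\otimes\mathbb F_\ell$. Its class is zero, by (7) applied to that base.

Thus $\ell!\int_{\mathcal Q(V)}1+Nx=\beta x^\ell$. Taking $V=S$, for which $\mathcal Q(V)$ is empty, gives $\beta=N$. The congruence follows. ∎

**Lemma 5.3.** *Every element of $I$ is nilpotent.*

*Proof.* For $s\in S$, let $J_s\subset A^0(S)$ be the span of the varieties with empty fibre over $s$. It suffices to show that $I\subset J_s$ for every $s$. Indeed, each $x\in I$ is then represented on a closed set missing any given point. Finitely many of these closed sets have empty intersection, so a power of $x$ vanishes.

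Let $V$ have dimension zero. Repeat the proof of Proposition 5.1 with $K=1$, working only over the point $s$. Add to $\mathrm{Bad}$ the locus of positive-dimensional fibres of $W$. Then $\mathrm{Bad}_s$ has positive codimension in $T_s$. Choose $Z$ so that $Z_s$ is finite and misses it. Now $m[V]\equiv\pm[W_Z]$ modulo $\mathbb Z$, with $m\equiv1\pmod\ell$.

The two linear forms define an incidence divisor $W'\subset W_Z\times_ZP_1$, where $P_1$ is a $\mathbb P^1$-bundle over $Z$. It has the same class as $W_Z$.

Let $R$ be the semilocal ring of $Z$ at $Z_s$. Then $W'_R\subset\mathbb P^1_R$ is a finite flat divisor, given by a form $F$ of constant degree. Embed $W'$ in $P=P_1\times\mathbb P^M$ so that the coordinate $u_0$ has no zero on $W'_R$.

Choose forms $g_0,\dots,g_M$ on $\mathbb P^1_R$, of the same large degree, such that $g_0$ has no zero on $W'_R$ and $g_i/g_0=u_i/u_0$ there. Then $W'_R$ is the complete intersection
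$$F=0,\qquad g_0u_i-g_iu_0=0\quad(1\le i\le M).$$

Let $L_0,\dots,L_M$ be the line bundles of these equations. The equations give sections of the $L_i(-E)$ on $(\mathrm{Bl}_{W'}P)_R$ with no common zero. After twisting by a power of an ample bundle on $Z$, these sections extend to $\mathrm{Bl}_{W'}P$. Their common zero locus has empty fibre over $s$. By (3), $[W']\in\mathbb Z+J_s$.

Varying $\ell$ gives $[V]\in\mathbb Z+J_s$. Since $\deg$ kills $J_s$, we obtain $I\subset J_s$. ∎

For $x\in I$, the two lemmas give $x\equiv x^{\ell^j}=0\pmod\ell$ for large $j$. So $I=\ell I$ for every $\ell$. Since $d!\,I=0$, we conclude that $I=0$.

### 5.4 Conclusion

We have shown that $\underline\Omega^*(S)$ vanishes above degree $d$, that $A^i(S)=0$ for $i<0$, and that $A^0(S)=\mathbb Z$. By the graded Nakayama lemma, $1$ and the classes of positive degree generate $\underline\Omega^*(S)$ over $\mathbb L$.

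Restriction to a residue field kills the classes of positive degree and is injective on $\mathbb L\cdot1$. So the sum in part 2 is direct.

If $d\le1$, then $\underline\Omega^1(S)=A^1(S)$, and Proposition 5.1 gives part 3. All these arguments pass to the quotient $\Omega^*(S)$. ∎

## 6. Proof of Theorem B

In §§6.1–6.3 the field $k$ is infinite.

### 6.1 The ring $\Omega_*(k)$

Work in (sm). A variety $V$ of dimension $n\geq1$ embeds in $\mathbb P^{2n+1}$. The group $K_0(\mathbb P^{2n+1})$ is generated by line bundles. So Lemma 2.3 shows that $n!\,[V]$ is a multiple of $[\mathbb P^n]=0$.

Together with Proposition 4.2, this gives $A_n(k)=0$. A variety of dimension zero is a divisor in $\mathbb P^1$, so the point generates $A_0(k)$.

In $\Omega_*(k)/\mathbb L_{>0}$, the formal group law is additive. The section axiom and Bertini show that this quotient is generated by classes of varieties and satisfies (1). It is therefore a quotient of $A_*(k)$. By the graded Nakayama lemma, $\mathbb L\to\Omega_*(k)$ is surjective.

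### 6.2 The ring $\omega=\omega_*(k)$

We adapt [LP] so that only transverse divisors occur.

A *frame* on $Y$ for line bundles $L_1,\dots,L_j$ is a list of at least $\dim Y+2$ divisors in each $|L_i|$, all smooth and meeting transversally. For a monomial $x^I$, let $\langle x^I\rangle_Y\in\omega$ be the class of the intersection of $I_i$ divisors from the $i$-th list, for all $i$.

This class does not depend on which divisors are chosen from the lists: blow up the base locus of the pencil joining two of them. Extend $\langle\ \rangle_Y$ linearly to $\omega[[x_1,\dots,x_j]]$. Such intersections inherit frames.

**Towers.** Let $F$ be an iterated projective bundle with a linear $\mathbb G_m^2$-action. Let $F(Y;L,M)$ be the $F$-bundle associated with line bundles $L,M$. We claim that there is a series $P_F\in\omega[[y,z]]$ such that
$$[F(Y;L,M)]=\langle P_F\rangle_Y$$
for every frame for $(L,M)$.

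Take $H\in|L|$ from the frame. Form the associated $F$-bundle over $\mathrm{Bl}_{H\times0}(Y\times\mathbb P^1)$, using $L(-E)$ and $M$. Its double point relation reads
$$[F(Y;L,M)]=[F(Y;\mathcal O,M)]+[F'(H;L,M)]-[F''(H;L,M)],$$
where the towers $F',F''$ depend only on $F$. Do the same for $M$, and use $[F(Y;\mathcal O,\mathcal O)]=[F][Y]$. Iterating on the divisors defines $P_F$.

**Sums of divisors.** Let $A,B,C\subset Y$ be transverse smooth divisors with $A+B\sim C$. Blow up $A\cap C$, and then the intersection of the strict transforms of $B$ and $C$. The pencil becomes a double point degeneration, giving
$$[C]=[A]+[\mathrm{Bl}_{A\cap B\cap C}B]-[\mathbb P_{A\cap B}(\mathcal O(B)\oplus\mathcal O)].$$

By deformation to the normal cone, the blow-up term differs from $[B]$ by towers over $A\cap B\cap C$. All these towers are built from $\mathcal O(B)$ and $\mathcal O(C)$. Hence there is a universal homogeneous series $u\in\omega[[y,z]]$ such that
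$$[C]=[A]+[B]+\langle y\,u(y,z)\rangle_A,\tag{8}$$
whenever $B$ and $C$ belong to a frame transverse to $A$.

**The formal group law.** Define $\Phi(x,y)$ by the equation $\Phi=x+y+xy\,u(y,\Phi)$. Consider a frame containing $L$, $M$ and $L\otimes M$, with variables $x,y,z$. Applying (8) on all intersections shows that $\langle\ \rangle_Y$ kills the ideal generated by $z-\Phi(x,y)$.

On $\mathbb P^a\times\mathbb P^b$ we have $\langle x^iy^j\rangle=[\mathbb P^{a-i}][\mathbb P^{b-j}]$. So a power series is determined, triangularly, by its values on products of projective spaces.

Frames for $\mathcal O(1,0),\mathcal O(0,1),\mathcal O(1,1)$ exist by Bertini, chosen in this order. The same is true on triple products, for either bracketing. Smooth divisors in a very ample linear system all have the same class. It follows that $\Phi$ is commutative and associative. We obtain a graded homomorphism $\mathbb L\to\omega$.

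Modulo $\mathbb L_{>0}\omega$ we have $\Phi=x+y$, and hence $u=0$. So (8) gives $[C]\equiv[A]+[B]$ for every smooth $A$ and very ample $B,C$. This implies (1). Thus $\omega/\mathbb L_{>0}\omega$ is a quotient of $A_*(k)$, and $\mathbb L\to\omega$ is surjective.

### 6.3 Chern numbers

Put $e(t)=t+b_1t^2+b_2t^3+\cdots$. Let $\tau$ be the multiplicative class associated with $t/e(t)$, and set
$$\theta(Y)=\int_Y\tau(T_Y)\in\mathbb Z[b_1,b_2,\dots].$$
This records all the Chern numbers of $Y$. A smooth divisor $D\subset Y$ satisfies $\theta(D)=\int_Y\tau(T_Y)e(D)$.

Send $[Y,L_1,\dots,L_r]$ to $\int_Y\tau(T_Y)\prod e(c_1L_i)$. This defines $\theta$ on $\Omega_*(k)$. On $\mathbb L$ it classifies the law $e(e^{-1}x+e^{-1}y)$, so it is injective there by Lazard's theorem.

The map $\theta$ also respects double point relations. Indeed, $e(a+b)-e(a)-e(b)$ is divisible by $ab$. So for a degeneration of $Y_\infty$ to $A\cup B$, the defect $\theta(Y_\infty)-\theta(A)-\theta(B)$ depends only on $D=A\cap B$ and its normal bundle in $A$. Deformation to the normal cone of $D\subset A$ shows that this defect is $-\theta(\mathbb P_D)$.

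Finally, $\theta(\Phi)=e(e^{-1}x+e^{-1}y)$. Both sides satisfy the same triangular equations, given by smooth hypersurfaces of bidegree $(1,1)$. So both surjections from $\mathbb L$ are isomorphisms, and $\theta$ is injective on both rings.

### 6.4 Finite fields

Let $k$ be finite. In either theory, disjoint reduced divisors of the same degree on $\mathbb P^1$ have the same class. Compare a point of degree $j\ge2$ with the union of a point of degree $j-1$ and another rational point. By induction, $[\operatorname{Spec}k']=[k':k]$ for every finite extension $k'$. So base change to $k'$, followed by push-forward, is multiplication by $[k':k]$.

An element of $\ker\theta$ vanishes over the $\mathbb Z_q$-extension of $k$, for each prime $q$, and hence over a finite layer of it. It is therefore killed both by a power of 2 and by a power of 3, so it is zero.

By base change, the image of $\theta$ lies in $\theta(\mathbb L)$. It contains the coefficients of the formal group law, since these are polynomials in the classes of projective spaces and of smooth hypersurfaces of bidegree $(1,1)$. This completes the proof. ∎
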